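\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Tight bounds for the excess of hypergraph cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The size of an $r$-cut of a $k$-uniform hypergraph is the number of edges meeting all $r$ parts, and its excess is the amount by which it beats a random $r$-cut. Conlon, Fox, Kwan and Sudakov proved that, if $k\ge4$ or $r\ge3$, then $m$ edges force an $r$-cut with excess $\Omega(m^{5/9})$, and they conjectured that the right bound is $\Omega(m^{2/3})$. We determine the order of the guaranteed excess for all $k$ and $r$. The conjecture is true except for $3$-cuts of $3$-uniform and $4$-uniform hypergraphs. In these two cases it is false, and the correct order is $m^{2/3}(\log\log m/\log m)^{1/3}$.
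\end{abstract}

\section{Introduction}

A \emph{cut} of a graph splits the vertices into two parts, and its \emph{size} counts the edges running between them. The largest size of a cut, known as the \emph{max-cut}, is a basic parameter in both computer science and combinatorics. On the algorithmic side, it is the subject of the semidefinite approximation algorithm of Goemans and Williamson~\cite{GW}. On the extremal side, one asks how far the max-cut of an $m$-edge graph must lie above $m/2$, the average size of a cut. Edwards~\cite{Edw} showed that the answer has order $\sqrt m$. Here we answer the same question for hypergraphs.

\subsection{Max-cut for hypergraphs}

Fix $2\le r\le k$. An \emph{$r$-cut} of a $k$-uniform hypergraph, or \emph{$k$-graph}, is a partition of its vertices into $r$ parts. An edge is \emph{multicoloured} if it meets every part, and the \emph{size} of the cut is the number of multicoloured edges. This notion goes back to Erd\H os and Kleitman~\cite{EK}. The \emph{excess} (also called the surplus) of an $r$-cut is its size minus the expected size of a uniformly random $r$-cut.

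Conlon, Fox, Kwan and Sudakov~\cite{CFKS} observed that $2$-cuts of $3$-graphs behave like cuts of graphs, so that the excess guaranteed by $m$ edges is $\Theta(\sqrt m)$. Their main theorem gives excess $\Omega(m^{5/9})$ whenever $k\ge4$ or $r\ge3$. They also showed that the maximum excess can be $O(m^{2/3})$, using the complete $3$-graph for $k=3$ and the random $k$-graph with $n$ vertices and density $n^{3-k}$ for $k\ge4$. They conjectured~\cite[Conjecture~8.1]{CFKS} that these examples have the optimal order.

There have been two improvements since. R\"aty and Tomon~\cite{RT} obtained the bound $\Omega(m^{3/5}/\log^2m)$ when $r\ge3$ and $r\in\{k-1,k\}$. Janzer and Portier~\cite{JP} obtained $\Omega(m^{2/3-\eps})$ for all $r$, provided that $k$ is large in terms of $\eps$. As far as we know, the exponent $2/3$ had not been reached for any pair $(k,r)$. We prove the conjecture for all pairs but two.

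\begin{theorem}\label{thm:main}
Fix $2\le r\le k$ with $k\ge4$ and $(k,r)\ne(4,3)$. Then every $k$-graph with $m$ edges has an $r$-cut with excess $\Omega(m^{2/3})$.
\end{theorem}

For the two remaining pairs the conjecture fails.

\begin{theorem}\label{thm:upper}
Let $k\in\{3,4\}$. For every large $m$, there is a $k$-graph with $m$ edges in which every $3$-cut has excess
\[
O\Big(m^{2/3}\Big(\frac{\log\log m}{\log m}\Big)^{1/3}\Big).
\]
\end{theorem}

This construction is optimal, including the iterated logarithm.

\begin{theorem}\label{thm:cubic}
Let $k\in\{3,4\}$ and let $m$ be large. Then every $k$-graph with $m$ edges has a $3$-cut with excess
\[
\Omega\Big(m^{2/3}\Big(\frac{\log\log m}{\log m}\Big)^{1/3}\Big).
\]
\end{theorem}

The lower bounds allow repeated edges, while the hypergraphs in Theorem~\ref{thm:upper} have none.

Let us indicate where the two behaviours come from. The expected excess of a biased random cut is a polynomial in the biases. We want to exploit its part of degree $s$, where $s=4$ in Theorem~\ref{thm:main} and $s=3$ in Theorem~\ref{thm:cubic}. The classical way to make an $s$-linear form large, familiar from the Bohnenblust--Hille inequality~\cite{BH}, is to choose $s-1$ arguments at random and fit the last one to them. Here this may fail, since the fitted vector can make the quadratic part very negative. We therefore split the form into spectral scales. At a scale where the quadratic loss is too large by a factor $R$, there is room to amplify each random argument by $\sqrt R$, which multiplies the gain by $R^{(s-1)/2}$. For $s=4$ the resulting estimates form a convergent geometric series. For $s=3$ gain and loss balance at every scale, and our construction uses many scales at once.

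\subsection{Structure of the paper}

Section~\ref{sec:upper} proves Theorem~\ref{thm:upper} and can be read on its own. In Section~\ref{sec:red} we reduce both lower bounds to an inequality for tensors, and in Section~\ref{sec:gauss} we introduce the random biases used to prove it. Theorems~\ref{thm:main} and~\ref{thm:cubic} are proved in Sections~\ref{sec:quartic} and~\ref{sec:cubic}, respectively.

\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$, where $C$ depends only on $k$ and $r$. The same convention applies to $O$, $\Omega$ and $\Theta$. For a set $J$ of vertices, $d(J)$ is the number of edges containing $J$, and $x^J=\prod_{v\in J}x_v$.

The Euclidean norm of a vector, matrix or tensor is $\|\cdot\|_2$, and $\ip\cdot\cdot$ is the corresponding inner product. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_*$ is the sum of the singular values, and $\preceq$ is the positive semidefinite order. We identify tensors with multilinear forms, and abbreviate $Q(x,x)$ to $Q(x)$ for a symmetric matrix $Q$.

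The \emph{slice} $B_u$ of a tensor $B$ is obtained by setting its first index to $u$. For a set $I$ of index positions, the \emph{flattening} $B_{[I]}$ is $B$ viewed as a matrix, with the indices in $I$ labelling the rows and the others labelling the columns. We write $(M_1\otimes\dots\otimes M_s)B$ for the result of applying the matrix $M_i$ to the $i$th index, for each $i$. If all $\|M_i\|\le1$, this increases none of the above norms of any flattening.

\section{Upper bounds}\label{sec:upper}

If every triple on $n$ vertices is given weight $p$, the total weight is $m=\Theta(pn^3)$ and the maximum excess is $O(pn^2)=O(p^{1/3}m^{2/3})$. We will round these weights to $0$ and $1$ in large blocks, so that a cut can profit from the rounding only by being unbalanced on the blocks. A few extra edges will then penalise such cuts.

\subsection{Selecting triples}

Let $N$ be large, and put $q=\lfloor cN\rfloor$ and $p=1/q$ for a small constant $c>0$. Until $c$ is fixed, implied constants do not depend on it. Let $\Gamma$ be an elementary abelian $2$-group of order $M\in[N,2N)$, with an arbitrary linear order, and let $t$ be a multiple of $N^{N+1}$. The vertex set is
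\[
V=\Gamma\times\ZZ_q^3\times\ZZ_t,\qquad n=|V|.
\]
Thus a vertex $v$ has a \emph{class} in $\Gamma$, three \emph{labels} $\sigma_1(v),\sigma_2(v),\sigma_3(v)\in\ZZ_q$, and a \emph{position} in $\ZZ_t$. A set of vertices is \emph{transversal} if its classes are distinct. Split $\ZZ_t$ into equal parts $\Omega_1,\dots,\Omega_N$. For $b\in[N]$, let $\cP_b$ be a partition of $\Omega_b$ and $\cP_b'$ a partition of $\ZZ_t$, each into $N^b$ equal parts.

Each $3$-subset of $\Gamma$ lies in a unique $4$-subset with sum zero. For each such $4$-subset $F$ and each $a\in F$, number the three triples of $F$ containing $a$ by $1,2,3$. Every triple $\mathbf a=(a_1<a_2<a_3)$ then has a \emph{pattern} $(i_1,i_2,i_3)\in[3]^3$, where $i_j$ is the number it received from $a_j$.

For all $\mathbf a$, $b$, $P\in\cP_b$ and $P'\in\cP_b'$, we will choose a permutation $\pi_{\mathbf a,P,P'}$ of $\ZZ_q$. Consider vertices $u,v,w$ whose classes form the triple $\mathbf a=(a_1<a_2<a_3)$, with pattern $(i_1,i_2,i_3)$. The position of $u$ determines $b$ and a part $P\in\cP_b$, and the position of $v$ then determines a part $P'\in\cP'_b$. Call $\{u,v,w\}$ \emph{selected} if
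\begin{equation}\label{eq:sel}
\sigma_{i_1}(u)+\sigma_{i_2}(v)=\pi_{\mathbf a,P,P'}(\sigma_{i_3}(w)).
\end{equation}
Given the classes and positions, any two of the labels in \eqref{eq:sel} determine the third.

For $P\subseteq\ZZ_t$, a \emph{$P$-cell} consists of all vertices with position in $P$, a given class, and a given value of one given label. There are $3Mq$ such cells. For $x\in\RR^V$, let $\alpha_b$ list the sums of $x$ over the $P$-cells with $P\in\cP_b$. Define $\beta_b$ in the same way from $\cP'_b$, and $\gamma$ from the $\ZZ_t$-cells. We measure imbalance by the positive semidefinite form
\[
\kappa(x)=\|\gamma\|_2^2+\sum_{b=1}^N\Big(\|\alpha_b\|_2^2+\frac1N\|\beta_b\|_2^2\Big).
\]
Its matrix has entries $\kappa_{uv}\in[0,9]$, which vanish when $u$ and $v$ have different classes.

\begin{lemma}\label{lem:round}
The permutations can be chosen so that, for all $x\in[-1,1]^V$,
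\[
\Big|\sum_{\text{\rm transversal triples }J}\big(\one_{J\text{ \rm selected}}-p\big)x^J\Big|\lesssim\frac{n\,\kappa(x)}{\sqrt{qN}}.
\]
\end{lemma}

\begin{proof}
Choose them uniformly and independently. Split the sum according to $b$ and the pattern, and consider one part of it. Let $\alpha,\beta,\gamma'$ be the subvectors of $\alpha_b,\beta_b,\gamma$ belonging to the labels in this pattern. Put $e(z)=\exp(2\pi iz/q)$ and $\hat\alpha(\xi)_{a,P}=\sum_\sigma\alpha_{a,P,\sigma}e(-\xi\sigma)$, and define $\hat\beta$ similarly. By Fourier expansion of \eqref{eq:sel}, our part of the sum is $q^{-1}\sum_{\xi\ne0}Y_\xi(\hat\alpha(\xi),\hat\beta(\xi),\gamma')$, where
\[
Y_\xi(y,y',y'')=\sum_{\mathbf a,P,P'}\ \sum_{\sigma\in\ZZ_q}y_{a_1,P}\,y'_{a_2,P'}\,y''_{a_3,\sigma}\,e\big(\xi\pi_{\mathbf a,P,P'}(\sigma)\big)
\]
and $\mathbf a$ ranges over the triples with the given pattern.

Fix $\xi\ne0$ and complex unit vectors $y,y',y''$. Then $Y_\xi(y,y',y'')$ has mean zero. Reveal the permutations in turn, exposing the values of each in decreasing order of $|y''_{a_3,\sigma}|$. Two outcomes of a step can be coupled by one transposition, so the corresponding martingale difference is at most $4|y_{a_1,P}y'_{a_2,P'}y''_{a_3,\sigma}|$. The squares of these bounds sum to at most $16$, so Azuma's inequality gives $\Pr(|Y_\xi(y,y',y'')|>\lambda)\le4e^{-\lambda^2/64}$. The three unit spheres have $1/6$-nets of size $e^{O(MN^b)}$. Hence, with probability at least $1-e^{-MN^b}$, the form $Y_\xi$ is $O(\sqrt{MN^b})$ on all unit vectors. Fix permutations for which this holds for every $b$, every pattern and every $\xi\ne0$.

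Put $\rho_b=MqN^b$. By Cauchy--Schwarz and Parseval, the sum in the lemma is at most a constant times
\begin{equation}\label{eq:scales}
q^{-1/2}\|\gamma\|_2\sum_b\sqrt{\rho_b}\,\|\alpha_b\|_2\|\beta_b\|_2.
\end{equation}
We may assume that $\kappa(x)>0$. Each of $\alpha_b$ and $\beta_b$ involves $3\rho_b$ cells, of sizes $n/(N\rho_b)$ and $n/\rho_b$, respectively. Therefore
\[
\|\alpha_b\|_2\lesssim\min\Big\{\sqrt{\kappa(x)},\frac n{N\sqrt{\rho_b}}\Big\},\qquad
\|\beta_b\|_2\lesssim\min\Big\{\sqrt{N\kappa(x)},\frac n{\sqrt{\rho_b}}\Big\}.
\]
With $z_b=\sqrt{\kappa(x)\rho_b}/n$, these give
\[
\sqrt{\rho_b}\,\|\alpha_b\|_2\|\beta_b\|_2\lesssim n\sqrt{\frac{\kappa(x)}N}\,\min\Big\{Nz_b,\ 1,\ \frac1{\sqrt Nz_b}\Big\}.
\]
The $z_b$ form a geometric progression with ratio $\sqrt N$, so at most two lie in $[1/N,1/\sqrt N]$, and the minima sum to $O(1)$. Substituting in \eqref{eq:scales} and using $\|\gamma\|_2\le\sqrt{\kappa(x)}$ finishes the proof.
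\end{proof}

\subsection{The hypergraphs}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first define the \emph{main edges}. For $k=3$ these are the selected triples. For $k=4$ they are the transversal $4$-sets whose classes sum to zero, whose positions sum to zero, and all of whose triples are selected. A selected triple extends to exactly one such set. Indeed, the class and position of the fourth vertex are forced, and the three remaining instances of \eqref{eq:sel} then each determine a different one of its labels. So, for both values of $k$, a triple lies in one main edge if it is selected and in none otherwise. There are $\Theta(pn^3)$ main edges.

Next we add \emph{auxiliary edges}. Write $\kappa_E=\sum_{\{u,v\}\subseteq E}\kappa_{uv}$, the sum being over pairs of distinct vertices. Include each non-transversal $k$-set $E$ independently, with probability
\[
p(1+\kappa_E)\quad\text{if }k=3,\qquad
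\frac pn\big(M\cdot\one_{\text{the classes of $E$ sum to }0}+\kappa_E\big)\quad\text{if }k=4.
\]
The expected number of auxiliary edges is $O(pn^3/M)$. By Bernstein's inequality and a union bound, with high probability each of the $3^n$ cuts has excess within $O(\sqrt{pn^4/M}+n)=O(pn^2)$ of its expectation, and there are $\Theta(pn^3)$ edges in all. We show that every fixed $3$-cut has expected excess at most $O(pn^2)$.

For $i\in[3]$, let $x^i$ be the indicator vector of the $i$th part minus $\frac13\one$, and let $X_i=\sum_vx^i_v$. For a triple $J=\{u,v,w\}$, put
\[
\phi_J(x)=2x_ux_vx_w-\tfrac13(x_ux_v+x_vx_w+x_wx_u).
\]
Checking the three types of colouring gives $\one_{J\text{ multicoloured}}-\frac29=\sum_i\phi_J(x^i)$. A multicoloured $4$-set contains exactly two multicoloured triples, so the excess is $\frac1{k-2}\sum_i\sum_Jd(J)\phi_J(x^i)$.

Replace the contribution of the main edges to $d(J)$ by $p\one_{J\text{ transversal}}$. This does not change the quadratic terms, because two vertices in different classes form a selected triple with exactly a $p$-fraction of each other class. Lemma~\ref{lem:round} bounds the change in the cubic terms. After the replacement, the expectation of $d(J)$ is
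\[
p\Big(1+\kappa_J+\frac{k-3}n\sum_{u\in J}(\kappa\one)_u\Big),
\]
up to errors whose absolute values sum to $O(pn^2)$. These weights are $O(p)$. At a further cost of $O(pn^2)$, we may therefore sum over all ordered triples, allowing repetitions, and divide by $6$. For $x=x^i$ and $X=X_i$, the three terms of the weight give
\begin{multline*}
\frac p6(2X^3-nX^2)+\frac p2\Big(2X\kappa(x)-\frac n3\kappa(x)-\frac23X\kappa(x,\one)\Big)\\
+\frac{(k-3)p}{2n}\Big(2X^2\kappa(x,\one)-\frac{2n}3X\kappa(x,\one)-\frac13X^2\kappa(\one)\Big).
\end{multline*}
Since $\kappa(x)\le\kappa(\one)\le9n^2/M$, both $\kappa(x)$ and $|\kappa(x,\one)|$ are at most $3n\sqrt{\kappa(x)/M}$. So the last display is at most
\[
\frac p6\big(2X^3-nX^2-n\kappa(x)\big)+O\Big(\frac{pn}{\sqrt M}\big(X^2+\kappa(x)\big)\Big).
\]
As $\sum X_i=0$ and $\sum X_i^2\le2n^2/3$, we have $\sum X_i^3\le(\sum X_i^2)^{3/2}/\sqrt6\le\frac n3\sum X_i^2$. Altogether, $k-2$ times the expected excess is at most
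\[
O(pn^2)-pn\Big(\frac1{18}-O\big(M^{-1/2}+\sqrt{q/N}\big)\Big)\sum_i\big(X_i^2+\kappa(x^i)\big).
\]
Fixing $c$ small enough, this is at most $O(pn^2)$ for all large $N$.

We have found a $k$-graph with $m'=\Theta(pn^3)$ edges and maximum excess $O(m'^{2/3}N^{-1/3})$. Given $m$, take $N=\lfloor\log m/(10\log\log m)\rfloor$. Then $Mq^3N^{N+1}\le m^{1/9}$, so we can choose $t$ with $\Omega(m)\le m'\le m$. To reach exactly $m$ edges, repeat with $m-m'$ in place of $m$ and take a disjoint union, ending with a bounded number of disjoint edges. The maximum excess is additive over components and the remainders decay geometrically, so the bound is preserved.
\end{proof}

\section{Reductions for the lower bounds}\label{sec:red}

From now on $H$ is a $k$-graph, possibly with repeated edges, with $m\ge1$ edges, vertex set $V$ and no isolated vertices. Let $S$ be the maximum excess of an $r$-cut of $H$. Put $s=4$ in the setting of Theorem~\ref{thm:main} and $s=3$ in the setting of Theorem~\ref{thm:cubic}.

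\subsection{Passing to a polynomial}

\begin{lemma}\label{lem:poly}
There are $c_2,\dots,c_k$, depending only on $k$ and $r$, with $c_2<0$ and $c_s\ne0$, such that
\[
f(x):=\sum_{j=2}^kc_j\sum_{|J|=j}d(J)x^J\le S\qquad\text{for all }x\in[-1,1]^V.
\]
If $s=3$, then $f$ has degree $3$.
\end{lemma}

\begin{proof}
Take $\xi\in[-1,1]^r$ with sum zero, and put each vertex $v$ independently in part $i$ with probability $(1+x_v\xi_i)/r$. By inclusion--exclusion, an edge $e$ is multicoloured with probability $\sum_{J\subseteq e}c_{|J|}x^J$, where
\[
c_j=r^{-k}\sum_{I\subseteq[r]}(-1)^{r-|I|}|I|^{k-j}\Big(\sum_{i\in I}\xi_i\Big)^j.
\]
By symmetry $c_1=0$, so $f(x)$ is the expected excess and is at most $S$.

If $r\le k-2$, take $\xi=(1,-1,0,\dots,0)$. For even $j\ge2$, the number $-r^kc_j/2$ counts the maps $[k-j]\to[r-1]$ whose image contains $[r-2]$. Hence $c_2,c_4<0$.

If $r\ge k-1$, setting all $x_v=t$ shows that $\sum_j\binom kjc_jt^j$ is a positive multiple of $\prod_i(1+t\xi_i)$. For $r\ge4$, take $\xi=(1,-1,1,-1,0,\dots,0)$, so that the product is $1-2t^2+t^4$. For $r=3$, take $\xi=(1,-\frac12,-\frac12)$, so that it is $1-\frac34t^2+\frac14t^3$.
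\end{proof}

To turn unbounded random variables into biases, we use the sine function. If $G$ has mean zero and variance at most $1$, then $\E\cos G\ge1/2$, and we define
\[
[G]=\frac{\sin G}{\E\cos G}\in[-2,2].
\]
For centred jointly Gaussian $G,G'$ with covariance $\sigma$, and with $\eta=e^{-(\Var G+\Var G')/2}\le e^{-|\sigma|}$, we have
\begin{equation}\label{eq:trig}
\E\sin G\sin G'=\eta\sinh\sigma,\qquad\Cov(\cos G,\cos G')=\eta(\cosh\sigma-1).
\end{equation}
These have absolute values at most $|\sigma|$ and $\sigma^2$, respectively. The next lemma does for us what the Gaussian rounding theorem of Janzer and Portier~\cite{JP} does for them: it shows that terms of higher degree cause only quadratic errors.

\begin{lemma}\label{lem:sine}
Let $G_1,\dots,G_k$ be centred and jointly Gaussian with covariances $\sigma_{ij}$, and write $Y_I=\prod_{i\in I}\sin G_i$.
\begin{enumerate}
\item[(a)] If $I,I'$ are disjoint and of even size, then $|\Cov(Y_I,Y_{I'})|\lesssim\sum_{i\in I,\,j\in I'}\sigma_{ij}^2$.
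\item[(b)] If $|I|\ge3$, then $|\E Y_I|\lesssim\sum_{i\ne j\in I}\sigma_{ij}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|I|$ even, $Y_I$ is an average of terms $\pm\cos(\sum_{i\in I}\pm G_i)$, so (a) follows from \eqref{eq:trig}. In (b), the expectation vanishes for odd $|I|$. For even $|I|$, split $I$ into pairs. By (a), up to the permitted error, $\E Y_I$ is the product of the expectations for the pairs. There are at least two pairs $\{i,j\}$, each giving a factor of absolute value at most $\min\{1,|\sigma_{ij}|\}$.
\end{proof}

\subsection{Controlling degrees and codegrees}

Let $A$ be the matrix with zero diagonal and $A_{uv}=d(\{u,v\})$ for $u\ne v$. We will often use that $\sum_{J\supseteq\{u,v\}}d(J)\lesssim A_{uv}$.

The quantity $\|A\|_*$ is known as the energy. R\"aty and Tomon~\cite{RT} related it to the excess of multigraphs with a logarithmic loss, which Balla, Hambardzumyan and Tomon~\cite{BHT} removed for graphs. We need a version for hypergraphs. Its proof uses a weighted form of the matching argument in~\cite[Lemma~5.1]{CFKS}.

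\begin{lemma}\label{lem:energy}
We have $\|A\|_*\lesssim S$.
\end{lemma}

\begin{proof}
Build a matching greedily, considering pairs in decreasing order of $A_{uv}$. Set $a_u=a_v=A_{uv}$ for each matched pair, and $a_u=0$ for unmatched $u$. Then $A_{uv}\le a_u+a_v$ for all $u,v$. Independently for each matched pair, set $x_u=-x_v=\pm t$ at random, and set $x=0$ elsewhere. An edge containing $j$ matched pairs contributes $j(|c_2|t^2+O(t^4))$ to $\E f(x)$. Taking $t$ to be a small constant gives $\sum_ua_u\lesssim S$.

Let $P$ be the orthogonal projection onto the span of the eigenvectors of $A$ with negative eigenvalues. Since $\tr A=0$, we have $\ip AP=-\|A\|_*/2$. Take a centred Gaussian vector $G$ with covariance $P$, and let $x_u=[G_u]/2$. Then $\E x_ux_v=\frac14\sinh P_{uv}$, so Lemma~\ref{lem:sine}(b) gives
\[
S\ge\E f(x)=\frac{c_2}8\ip AP+O\Big(\sum_{u,v}A_{uv}P_{uv}^2\Big).
\]
As $\sum_vP_{uv}^2\le1$, the last sum is at most $2\sum_ua_u\lesssim S$.
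\end{proof}

In particular $S>0$. Define
\[
\nu=m/S,\qquad D=S/\nu=S^2/m.
\]
One should think of $\nu$ as the effective number of vertices and of $D$ as the codegree. The following lemma is essentially contained in \cite[Lemma~5.6]{CFKS} and \cite[Section~3]{JP}.

\begin{lemma}\label{lem:delete}
There is a constant $\eps>0$ such that every set $Z$ of at most $\eps\nu$ vertices is disjoint from at least $\eps m$ edges.
\end{lemma}

\begin{proof}
Suppose that $Z$ is a counterexample. Then $Z\ne\emptyset$, so $S\le\eps m$. At most $A(\one_Z)\le\|A\||Z|\lesssim\eps m$ edges have two or more vertices in $Z$. Thus all but $O(\eps m)$ edges have exactly one. Let $x=t$ on $Z$ and $x=-t/k$ elsewhere. An edge with exactly one vertex in $Z$ contributes
\[
|c_2|\frac{(k-1)(k+2)}{2k^2}t^2+O(t^3)
\]
to $f(x)$. Choosing first $t$ and then $\eps$ small gives $f(x)>\eps m$, a contradiction.
\end{proof}

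For both lower bounds we may assume that $S\le m^{2/3}$. Let $|A|=(A^2)^{1/2}$. Delete every vertex $u$ with $d(\{u\})>CS$ or $|A|_{uu}>CD$, and let $W$ be the set that remains. By Lemma~\ref{lem:energy}, at most $\eps\nu/2$ vertices are deleted if $C$ is a large constant. From now on all vectors and tensors are indexed by $W$. We extend vectors by zero when evaluating $f$, and $d(J)$ still refers to $H$.

Let $Q$ be the restriction of $|A|/D$ to $W$. Then $Q\succeq\pm A/D$ on $\RR^W$. Testing these inequalities on sums and differences of two basis vectors gives the last of the bounds
\begin{equation}\label{eq:Q}
\tr Q\lesssim\nu,\qquad Q_{uu}\lesssim1,\qquad A_{uv}/D\le(Q_{uu}+Q_{vv})/2\lesssim1.
\end{equation}
Define symmetric tensors $T$ and $U$ of order $s$ as follows. Put $T_{u_1\dots u_s}=d(\{u_1,\dots,u_s\})/D$ if the indices are distinct, and $0$ otherwise. Let $U$ equal $c/\sqrt S$ on the support of $T$ and $0$ elsewhere. For a small constant $c>0$, the degree bound and Lemma~\ref{lem:delete} give
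\begin{equation}\label{eq:U}
\|U_u\|_2\le1,\qquad\|U\|_2^2\le\nu,\qquad\ip TU\gtrsim\frac m{D\sqrt S}=\nu\cdot\frac m{S^{3/2}}.
\end{equation}
Also, fixing any two indices of $U$ leaves $O(D)$ nonzero entries. All these properties persist if up to $\eps\nu/2$ more vertices are removed from $W$. By \eqref{eq:U}, our task is to bound $\ip TU$ from above.

\section{Gaussian biases}\label{sec:gauss}

Besides integration by parts, we use two standard Gaussian facts. The first is the Poincar\'e inequality $\Var F\le\E\|\nabla F\|_2^2$. The second is hypercontractivity: for a multilinear form in boundedly many independent standard Gaussian vectors, with values in a Euclidean space, the $L^4$ norm is at most a constant times the $L^2$ norm.

\subsection{The random vectors}

Let $B$ be a tensor of order $s$ and let $M_2,\dots,M_s$ be matrices. Call these \emph{admissible} if all slices of $B$ and all rows of the $M_i$ have norm at most $1$. Given admissible data, take independent standard Gaussian vectors $g_2,\dots,g_s\in\RR^W$, and define
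\[
G_1(u)=B_u(g_2,\dots,g_s),\qquad G_i=M_ig_i\quad(i\ge2),\qquad X_i(u)=[G_i(u)].
\]
Thus $X_i\in[-2,2]^W$. The expectation of $G_1\otimes\dots\otimes G_s$ is
\[
\widetilde B=(\Id\otimes M_2\otimes\dots\otimes M_s)B.
\]
If we condition on every $g_j$ except $g_i$, then $G_1$ and $G_i$ are jointly Gaussian. Let $\sigma^i_{uv}$ be the conditional covariance of $G_1(u)$ and $G_i(v)$. It is obtained from $G_1(u)$ by replacing $g_i$ with the row $(M_i)_v$. Hence the numbers $\delta_{uv}=\sum_i\E(\sigma^i_{uv})^2$ satisfy
\begin{equation}\label{eq:delta}
\sum_{u,v}\delta_{uv}\lesssim\max_i\|M_i\|^2\,\|B\|_2^2.
\end{equation}
We first show that taking sines has little effect on the gain.

\begin{lemma}\label{lem:gain}
For admissible data, $\E\,T(X_1,\dots,X_s)=\ip T{\widetilde B}+O\big(\max_i\|M_i\|^2\|B\|_2^2\big)$.
\end{lemma}

\begin{proof}
Fix $u,v_2,\dots,v_s$, and write $G=G_1(u)$ and $y_i=G_i(v_i)$. We claim that
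\begin{equation}\label{eq:entry}
\E\Big([G]\prod_i[y_i]\Big)=\widetilde B_{uv_2\dots v_s}+O\Big(\sum_i\delta_{uv_i}\Big).
\end{equation}
By \eqref{eq:Q}, the entries of $T$ with two prescribed indices sum to $O(1)$, so the lemma follows from \eqref{eq:entry} and \eqref{eq:delta}.

Condition on all but $g_i$. Let $\sigma=\sigma^i_{uv_i}$, and let $\beta\ge\sigma^2$ be the conditional variance of $G$. The conditional expectations of $[y_i]\sin G$ and $y_i\sin G$ are $e^{-\beta/2}\sinh\sigma$ and $e^{-\beta/2}\sigma$, which differ by $O(\sigma^2)$. By Cauchy--Schwarz and hypercontractivity, we can therefore replace each $[y_i]$ in turn by $y_i$, at a cost of $O(\delta_{uv_i})$.

Let $\partial_i$ denote differentiation in $g_i$ along $(M_i)_{v_i}$, and let $\partial_I=\prod_{i\in I}\partial_i$. Integration by parts gives $\E(y_2\cdots y_s\sin G)=\E\,\partial_2\cdots\partial_s\sin G$. One term of this derivative is $\widetilde B_{uv_2\dots v_s}\cos G$. Each other term is bounded by a product of two or three factors $|\partial_IG|$ with $I\ne\emptyset$. Since $\E(\partial_IG)^2\le\min\{1,\delta_{uv_i}\}$ for $i\in I$, such a product has expectation $O(\sum_i\delta_{uv_i})$. Dividing by $\E\cos G$ proves \eqref{eq:entry}.
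\end{proof}

We turn to the loss. For a tensor $B$ of order $j\in\{2,3,4\}$, define
\[
\cN(B)=\max_{I:\ 1\in I,\ 2\notin I}\|B_{[I]}\|^2,\qquad
\cC(B)=\ip Q{B_{[1]}B_{[1]}^\top}+\cN(B)\sum_uQ_{uu}\|B_u\|_2^4.
\]
For a matrix, $\cN$ is the squared operator norm. If all slices of $B$ have norm at most $1$, then
\begin{equation}\label{eq:crude}
\cC(B)\lesssim\cN(B)\,\nu.
\end{equation}
Let $\cB=B(\cdot,\cdot,g_3,\dots,g_j)$, a random matrix. Bounding its operator norm would cost a logarithm, but we only need to apply it to smooth functions. For this we split a Gaussian into creation and annihilation operators, a device familiar from noncommutative Khintchine inequalities (see~\cite{HP}). Write $\nabla_Ih$ for the tensor obtained from $h$ by taking one gradient in each $g_i$ with $i\in I$.

\begin{lemma}\label{lem:fock}
Let $h=h(g_3,\dots,g_j)\in\RR^W$ be smooth, with all derivatives of polynomial growth. Then
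\[
\E\|\cB^\top h\|_2^2+\E\|\cB h\|_2^2\lesssim\cN(B)\sum_{I\subseteq\{3,\dots,j\}}\E\|\nabla_Ih\|_2^2.
\]
\end{lemma}

\begin{proof}
For a standard Gaussian vector $g$, multiplication by the coordinate $g(a)$ equals $\partial_a+\partial_a^*$, where $\partial_a^*$ is the adjoint of the partial derivative $\partial_a$. Integration by parts gives
\begin{equation}\label{eq:div}
\E\Big(\sum_a\partial_a^*F_a\Big)^2=\E\sum_aF_a^2+\E\sum_{a,b}(\partial_aF_b)(\partial_bF_a)\le\E\|F\|_2^2+\E\|\nabla F\|_2^2.
\end{equation}
Split each of $g_3,\dots,g_j$ in this way. Operators belonging to different $g_i$ commute, so $\cB^\top h$ becomes a sum of terms indexed by $I\subseteq\{3,\dots,j\}$. The term for $I$ is obtained by applying the fixed matrix $B_{[\{1\}\cup I]}^\top$ to $\nabla_Ih$, and then applying $F\mapsto\sum_a\partial_a^*F_a$ once in each remaining variable. The matrix has squared norm at most $\cN(B)$ and commutes with differentiation. By \eqref{eq:div}, each remaining variable introduces at most one gradient in that variable. This bounds $\E\|\cB^\top h\|_2^2$. Exchanging the first two indices does not change $\cN(B)$, so the other bound follows.
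\end{proof}

\begin{lemma}\label{lem:loss}
For admissible data, $\E Q(X_1)\lesssim\cC(B)$, and $\E Q(X_i)\lesssim\cC(M_i)$ for $i\ge2$.
\end{lemma}

\begin{proof}
The second statement is the first for a tensor of order $2$, so we treat $G=G_1$ and $X=X_1$ for $B$ of any order $j\le4$. We have $\E Q(G)=\ip Q{B_{[1]}B_{[1]}^\top}$. As $Q$ is a sum of matrices $zz^\top$, it suffices to show that, for every $z\in\RR^W$,
\begin{equation}\label{eq:remainder}
\E\ip z{X-G}^2\lesssim\cN(B)\sum_uz_u^2\|B_u\|_2^4.
\end{equation}
The function $\ip z{X-G}$ is odd in $g_2$. Its gradient in $g_2$ is $\cB^\top(z_uh_u)_{u\in W}$, where $h_u=\cos G(u)/\E\cos G(u)-1$. Apply the Poincar\'e inequality in $g_2$, and then Lemma~\ref{lem:fock} with $g_2$ fixed. This reduces \eqref{eq:remainder} to the bounds $\E\|\nabla_Ih_u\|_2^2\lesssim\|B_u\|_2^4$ for $I\subseteq\{3,\dots,j\}$.

For $I=\emptyset$, we have $\E h_u^2\le4\E(1-\cos G(u))^2\le\E G(u)^4\lesssim\|B_u\|_2^4$. For $I\ne\emptyset$, the chain rule and the inequality $|\sin t|\le|t|$ bound $\|\nabla_Ih_u\|_2$ by $O(1)$ products of two factors $\|\nabla_{I'}G(u)\|_2$, with $I'$ possibly empty. Each factor has $L^2$ norm $\|B_u\|_2$, so hypercontractivity completes the proof.
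\end{proof}

\subsection{Splitting into scales}\label{sec:levels}

Let $K$ be positive semidefinite with all $K_{uu}\le1$. Let $P_0$ be its spectral projection for $[0,2)$, and $P_j$ its spectral projection for $[2^j,2^{j+1})$ when $j\ge1$. We call $j$ a \emph{level}. Since $\|K\|\le|W|\le km$, only the first $O(\log m)$ levels occur. For an interval $I$ of levels, put $P_I=\sum_{j\in I}P_j$, and define $P_{<I}$, $P_{>I}$ and $P_{\ge I}$ in the same way. The room for amplification comes from the inequality
\begin{equation}\label{eq:flat}
2^j(P_{\ge j})_{uu}\le1,
\end{equation}
which is trivial for $j=0$ and follows from $2^jP_{\ge j}\preceq K$ otherwise.

For a symmetric tensor $Y$ of order $s$, let $Y^{(j)}$ be the sum of $(P_{j_1}\otimes\dots\otimes P_{j_s})Y$ over all $(j_1,\dots,j_s)$ whose second smallest entry, counted with multiplicity, is $j$. Then $Y=\sum_jY^{(j)}$ is an orthogonal decomposition. Put $Y^I=\sum_{j\in I}Y^{(j)}$. Recording whether each $j_i$ is below, in or above $I$, we see that $Y^I$ is a sum of $O(1)$ \emph{pieces}. After its indices are permuted, each piece has the \emph{sorted} form
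\begin{equation}\label{eq:sorted}
B=(\Pi_1\otimes\dots\otimes\Pi_s)Y,\quad\Pi_1\in\{P_{<I},P_I\},\quad\Pi_2=P_I,\quad\Pi_i\in\{P_I,P_{>I}\}\ \ (i\ge3).
\end{equation}
Since $T$ is symmetric, it is enough to consider sorted pieces when bounding $\ip T{Y^I}$. If $Y_{[1]}Y_{[1]}^\top\preceq CK$, then
\begin{equation}\label{eq:piece}
B_{[i]}B_{[i]}^\top\preceq CK\Pi_i\quad\text{for each }i,\qquad\text{and so}\qquad\|B_u\|_2^2\le C.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:quartic}

In this section $s=4$.

\begin{lemma}\label{lem:quartic}
Let $B,M_2,M_3,M_4$ be admissible with $\|B\|_2^2\le\nu$. If $R\ge1$ is an upper bound for $\cN(B)$ and all the $\|M_i\|^2$, then $|\ip T{\widetilde B}|\lesssim R\nu$.
\end{lemma}

\begin{proof}
Take independent uniform signs $\eps_1,\dots,\eps_4$, and let $x=\frac18\sum_i\eps_iX_i\in[-1,1]^W$. We first show that
\begin{equation}\label{eq:notlow}
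\E f(tx)\ge-O(RS)\qquad\text{for all }t\in[-1,1].
\end{equation}
For the quadratic part of $f$, Lemma~\ref{lem:loss} and \eqref{eq:crude} give $\E A(x)\le D\,\E Q(x)\lesssim DR\nu=RS$.

For the other parts, let $\Sigma=\cB\cB^\top$ be the covariance matrix of $G_1$ given $g_3$ and $g_4$, and put
\[
\gamma_{uv}=\delta_{uv}+\E\Sigma_{uv}^2+\sum_{i=2}^4(M_iM_i^\top)_{uv}^2.
\]
We claim that $|\E x^J|\lesssim\sum_{u\ne v\in J}\gamma_{uv}$ whenever $|J|\ge3$. After averaging over the signs, we need only bound $\E\prod_iX_i^{J_i}$ for partitions $J=J_1\cup\dots\cup J_4$ into sets of even size. For $i=2,3,4$ in turn, condition on all but $g_i$ and apply Lemma~\ref{lem:sine}(a) to $X_1^{J_1}$ and $X_i^{J_i}$. This replaces $X_i^{J_i}$ by its expectation at a cost of $O(\sum_{u\in J_1,v\in J_i}\delta_{uv})$. We are left with $\prod_i\E X_i^{J_i}$. If some $|J_i|\ge4$, we apply Lemma~\ref{lem:sine}(b), conditionally on $g_3,g_4$ when $i=1$. Otherwise at least two of the $J_i$ are pairs, and a pair $\{u,v\}$ gives a factor $O(\sqrt{\gamma_{uv}})$ by \eqref{eq:trig}. This proves the claim.

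The parts of degree at least $3$ therefore contribute $O(\sum_{u,v}A_{uv}\gamma_{uv})$ to $\E f(tx)$. By \eqref{eq:delta}, $\sum_{u,v}\delta_{uv}\lesssim R\nu$. Lemma~\ref{lem:fock}, with $h$ equal to row $u$ of $\cB$, gives $\sum_v\E\Sigma_{uv}^2\lesssim R\|B_u\|_2^2$. Finally, $\sum_v(M_iM_i^\top)_{uv}^2\le R$ for each $u$. By \eqref{eq:Q}, it follows that
\[
\sum_{u,v}A_{uv}\gamma_{uv}\lesssim DR(\nu+\tr Q)\lesssim RS,
\]
which proves \eqref{eq:notlow}.

Since $f\le S$ on the cube, we have $|f|\le2S-f$ there, so $\E|f(tx)|\lesssim RS$ for all $t\in[-1,1]$. The coefficient of $t^4$ in $f(tx)$ is $c_4D\,T(x,x,x,x)/24$. It is a fixed linear combination of the values of $f(tx)$ at $k+1$ fixed points $t$, so $\E|T(x,x,x,x)|\lesssim R\nu$. Multiplying by $\eps_1\eps_2\eps_3\eps_4$ and averaging gives $|\E\,T(X_1,\dots,X_4)|\lesssim R\nu$. Now apply Lemma~\ref{lem:gain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
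Use the levels of $K=U_{[1]}U_{[1]}^\top$, whose diagonal entries are at most $1$ by \eqref{eq:U}. Let $B$ be a sorted piece of $U^{(j)}$, and let $M_2=M_3=M_4=2^{j/2}P_{\ge j}$. These are admissible by \eqref{eq:flat} and \eqref{eq:piece}. Moreover $\|B\|_2^2\le\nu$ and $\widetilde B=2^{3j/2}B$.

By \eqref{eq:piece}, both $\|B_{[1]}\|^2$ and $\|B_{[2]}\|^2$ are at most $2^{j+1}$. A flattening of $U$ with two indices on each side is a symmetric nonnegative matrix with row sums $O(D/\sqrt S)$, and $D/\sqrt S=S^{3/2}/m\le1$. So the corresponding flattenings of $B$ have norm $O(1)$, and $\cN(B)\lesssim2^j$. Lemma~\ref{lem:quartic} now gives $|\ip TB|\lesssim2^{-j/2}\nu$. Summing over pieces and levels, we get $\ip TU\lesssim\nu$. By \eqref{eq:U}, this means that $m\lesssim S^{3/2}$.
\end{proof}

\section{3-cuts in 3-graphs and 4-graphs}\label{sec:cubic}

In this section we prove Theorem~\ref{thm:cubic}, so $s=3$ and $m$ is large. Write $\ell=\log m$. By \eqref{eq:U}, it suffices to prove that
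\begin{equation}\label{eq:goal}
\ip TU\lesssim\nu\sqrt{\ell/\log\ell}.
\end{equation}
Treating one level at a time will give the bound $\nu\sqrt\ell$. We then improve this by treating $\Theta(\log\ell)$ levels together.

\subsection{One level at a time}

\begin{lemma}\label{lem:cubic}
Suppose that the slices of $B$ and the rows of $M_2$ and $M_3$ have norm $O(1)$. Then, for $0<\theta\le1$,
\[
|\ip T{\widetilde B}|\lesssim\max_i\|M_i\|^2\|B\|_2^2+\theta\|M_3\|^2\nu+\theta^{-1}\big(\nu+\cC(B)+\cC(M_2)\big).
\]
\end{lemma}

\begin{proof}
After rescaling by constants we may assume that the data are admissible. As $f$ is cubic, the inequalities $f(\pm x)\le S$ give $|T(x,x,x)|\lesssim\nu+Q(x)$ on $[-1,1]^W$. By polarisation,
\[
|T(x,y,z)|\lesssim\nu+Q(x)+Q(y)+Q(z)\qquad\text{for }x,y,z\in[-2,2]^W.
\]
Apply this to $(X_1,X_2,\theta X_3)$, take expectations, and use Lemmas~\ref{lem:gain} and~\ref{lem:loss} together with \eqref{eq:crude}.
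\end{proof}

Say that a positive semidefinite matrix $K$ \emph{controls} a symmetric tensor $Y$ if all $K_{uu}\le1$ and $Q+Y_{[1]}Y_{[1]}^\top\preceq CK$ with $C=O(1)$. Put $w_j=\tr(KP_j)$ and $w_I=\tr(KP_I)$.

\begin{lemma}\label{lem:level}
If $K$ controls $Y$, then $|\ip T{Y^{(j)}}|\lesssim\theta\nu+\theta^{-1}(2^{-j}\nu+w_j)$ for all $j\ge0$ and $0<\theta\le1$.
\end{lemma}

\begin{proof}
Let $B$ be a sorted piece of $Y^{(j)}$, and take $M_2=2^{j/2}P_j$ and $M_3=2^{j/2}P_{\ge j}$, so that $\widetilde B=2^jB$. By \eqref{eq:piece}, we have $\|B_u\|_2\lesssim1$, $\|B\|_2^2\lesssim w_j$ and $\cN(B)\lesssim2^j$. The columns of $B_{[1]}$ lie in levels at most $j$ and $Q\preceq CK$, so $\cC(B)\lesssim2^jw_j$. For $j\ge1$ we have $\|M_2\|_2^2\le w_j$, and the same argument gives $\cC(M_2)\lesssim2^jw_j$. For $j=0$, \eqref{eq:crude} gives $\cC(M_2)\lesssim\nu$. Now apply Lemma~\ref{lem:cubic}.
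\end{proof}

If all slices of a symmetric tensor $Y$ have norm at most $1$, then a small constant multiple of $Q+Y_{[1]}Y_{[1]}^\top$ controls $Y$. Summing Lemma~\ref{lem:level} over the $O(\ell)$ levels, with $\theta=\ell^{-1/2}$, gives
\begin{equation}\label{eq:sqrtlog}
|\ip TY|\lesssim\sqrt\ell\,\big(\nu+\|Y\|_2^2\big).
\end{equation}
With $Y=U$, this already yields $S\gtrsim m^{2/3}/\ell^{1/3}$. It also lets us bound the Euclidean norm of $T$ itself.

\begin{lemma}\label{lem:frob}
After removing at most $\eps\nu/2$ vertices from $W$, we have $\|T\|_2^2\lesssim\ell\nu$ and $\|T_u\|_2^2\lesssim\ell$ for all $u$.
\end{lemma}

\begin{proof}
Let $\lambda=C\sqrt\ell$ for a large constant $C$, and let $F(y)=\sum_{u,v,w}T_{uvw}^2y_uy_vy_w$. Choose $y\in(0,1]^W$ maximising $\lambda^2\sum_u\log y_u-F(y)$. Then $y_u\partial_uF(y)\le\lambda^2$ for all $u$, with equality when $y_u<1$. Put $\mu=F(y)/\lambda^2$ and $Y_{uvw}=T_{uvw}y_uy_vy_w/\lambda$. Then $\|Y_u\|_2\le1$, $\|Y\|_2^2\le\mu$ and $\ip TY=\lambda\mu$. So \eqref{eq:sqrtlog} gives $C\mu\lesssim\nu+\mu$, and hence $\mu\le\eps\nu/6$ for large $C$. Since $\sum_uy_u\partial_uF(y)=3\lambda^2\mu$, at most $3\mu$ vertices have $y_u<1$. Once these are removed, $\|T\|_2^2\le\lambda^2\mu$ and $\|T_u\|_2^2\le\lambda^2$.
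\end{proof}

\subsection{Many levels at a time}

Remove the vertices given by Lemma~\ref{lem:frob}, restricting $Q$, $T$ and $U$ accordingly. All earlier estimates apply to the new set $W$. For the rest of the section let
\[
K=c\big(Q+U_{[1]}U_{[1]}^\top+\ell^{-1}T_{[1]}T_{[1]}^\top\big),
\]
where $c>0$ is a small constant. Then $K$ controls both $U$ and $T/\sqrt\ell$, and $\sum_jw_j\lesssim\nu$. Put
\[
h=\Big\lfloor\frac{\log_2\ell}{20}\Big\rfloor,\qquad\tau=2^h,\qquad\Lambda=\ell/h.
\]
Divide the integers into intervals of length $h$, with an offset to be chosen later. Their intersections with $\{0,1,2,\dots\}$ will be called \emph{windows}. Only the first $O(\Lambda)$ windows matter. Let $I_0$ be the one containing $0$.

For each window $I\ne I_0$, let $Z_I$ be the set of vertices $u$ such that $(KP_I)_{uu}>\tau^{-3}$, or $\|B_u\|_2^2>\tau^{-3}$ for some sorted piece $B$ of $U^I$. Put $Z_{I_0}=\emptyset$. Every sorted piece satisfies $\|B\|_2^2\lesssim w_I$, so
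\begin{equation}\label{eq:heavy}
|Z_I|\lesssim\tau^3w_I.
\end{equation}
Let $\cM_I$ be the operator on tensors which keeps the entries with at least two indices in $Z_I$ and sets the others to zero. Outside $Z_I$ there is enough room to use a single amplification for the whole window, as the next lemma shows.

\begin{lemma}\label{lem:light}
For every offset, $\sum_I|\ip T{U^I-\cM_IU^I}|\lesssim\sqrt\Lambda\,\nu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:level} with $\theta=1$, the window $I_0$ contributes $O(h\nu)$. Fix another window $I$, corresponding to the eigenvalues in $[R/\tau,R)$, say. We must bound $\ip TY$ for $O(1)$ tensors
\[
Y=(E_1\otimes E_2\otimes E_3)B^0.
\]
Here $B^0=(\Pi_1\otimes P_I\otimes\Pi_3)U$ is a sorted piece, each $E_i$ is the coordinate projection onto $Z_I$ or onto its complement, and at most one $E_i$ projects onto $Z_I$. If $\Pi_1=P_I$, we are free to exchange the first two indices. So we may assume that one of the following holds:
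\begin{enumerate}
\item[(i)] $E_2$ projects onto $W\setminus Z_I$. In this case put $\alpha=1$.
\item[(ii)] $E_1$ projects onto $W\setminus Z_I$, and $\Pi_1=P_{<I}$. In this case put $\alpha=\sqrt\tau$.
\end{enumerate}

The $E_i$ can move mass to much higher levels, and we first discard that mass. Let $P'$ be the spectral projection of $K$ for $[0,\ell^3R)$. Then $\Id-P'$ has rank $O(\nu/(\ell^3R))$ and diagonal entries at most $1/(\ell^3R)$. Let $Y'=(P'\otimes P'\otimes\Id)Y$. As $\|Y_{[1]}\|^2$ and $\|Y_{[2]}\|^2$ are $O(R)$, we have $\|Y-Y'\|_2^2\lesssim\nu/\ell^3$. Lemma~\ref{lem:frob} therefore gives
\begin{equation}\label{eq:leak}
|\ip T{Y-Y'}|\lesssim\nu/\ell.
\end{equation}

Now take
\[
B=\alpha(P'E_1\otimes\Id\otimes\Id)B^0,\qquad M_2=\alpha^{-1}\sqrt R\,P'E_2P_I,\qquad M_3=\sqrt{R/\tau}\,E_3P_{\ge I},
\]
so that $\widetilde B=R\tau^{-1/2}Y'$. The rows of $M_3$ have norm at most $1$. In both cases $\|B_{[1]}\|^2$ and $\|M_2\|^2$ are $O(R)$, with or without the factor $P'$. Hence this factor changes each slice of $B$ or $M_2$ by a tensor of squared norm $O(\ell^{-3})$. Using \eqref{eq:piece}, the inequality $RP_I\preceq\tau KP_I$ and the definition of $Z_I$, we obtain the following upper bounds, up to constant factors.
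\[
\begin{array}{l|ccc}
&\max_u\|F_u\|_2^2&\|F\|_2^2&\cN(F)\\\hline
\text{(i)},\ F=B&1&w_I&R\\
\text{(i)},\ F=M_2&\tau^{-2}&\tau w_I&R\\
\text{(ii)},\ F=B&\tau^{-2}&\tau w_I&\tau R\\
\text{(ii)},\ F=M_2&1&w_I&R/\tau
\end{array}
\]
The product along each row is at most $Rw_I$, which bounds the second term of $\cC(F)$ up to a constant. For the first term, let $w_I^+\ge w_I$ be the sum of the eigenvalues of $K$ in $[R/\tau,\ell^3R)$. The columns of $F_{[1]}$ lie in the range of $P'$, so
\[
\ip Q{F_{[1]}F_{[1]}^\top}\lesssim\ip{KP'}{F_{[1]}F_{[1]}^\top}\le\frac R\tau\|F\|_2^2+\|F_{[1]}\|^2w_I^+\lesssim Rw_I^+.
\]
Thus $\cC(B)+\cC(M_2)\lesssim Rw_I^+$. Lemma~\ref{lem:cubic} with $\theta=\sqrt{\tau/\Lambda}$ now gives
\[
|\ip T{Y'}|\lesssim\tau^{3/2}w_I+\nu/\sqrt\Lambda+\sqrt\Lambda\,\big(\nu/R+w_I^+\big).
\]
The values of $R$ form a geometric progression with ratio $\tau$, and $\ell^3\le\tau^{O(1)}$. So each eigenvalue is counted in $O(1)$ of the $w_I^+$, and $\sum_Iw_I^+\lesssim\nu$. Summing the last display and \eqref{eq:leak} over the $O(\Lambda)$ windows proves the lemma.
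\end{proof}

For the remaining entries we use the codegree bound, which says that few entries of $U$ have two indices in a small set. This applies to $U$ but not directly to $U^I$, so we move the spectral projection from $U$ to $T$.

\begin{lemma}\label{lem:heavy}
For some offset, $\big|\sum_I\ip T{\cM_IU^I}\big|\lesssim\sqrt\Lambda\,\nu$.
\end{lemma}

\begin{proof}
Fixing two indices of $U$ leaves $O(D)$ nonzero entries, so $\|\cM_IU\|_2^2\lesssim|Z_I|^2D/S=|Z_I|^2/\nu$. Lemma~\ref{lem:level}, with $Y=T/\sqrt\ell$ and $\theta=1$, gives $\|T^I\|_2^2=\ip T{T^I}\lesssim h\sqrt\ell\,\nu$. By \eqref{eq:heavy}, for every offset,
\[
\sum_I|\ip{T^I}{\cM_IU}|\lesssim h^{1/2}\ell^{1/4}\tau^3\nu\le h^{1/2}\ell^{2/5}\nu\lesssim\sqrt\Lambda\,\nu.
\]
Writing $I(j)$ for the window containing $j$, it remains to bound
\begin{equation}\label{eq:commutator}
\sum_I\ip T{\cM_IU^I}-\sum_I\ip{T^I}{\cM_IU}=\sum_{i,j}\ip{T^{(i)}}{(\cM_{I(j)}-\cM_{I(i)})U^{(j)}}.
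\end{equation}

Let $Y,Y'$ be $U$ and $T/\sqrt\ell$ in either order. We claim that, for all $j<i$ and every window $I$,
\begin{equation}\label{eq:orth}
|\ip{Y^{(i)}}{\cM_IY'^{(j)}}|\lesssim\sum_{b\ge i}2^{(j-b)/2}w_b.
\end{equation}
Consider pieces $F$ of $Y^{(i)}$ and $F'$ of $Y'^{(j)}$, not necessarily sorted. Two of the three indices of $F$ lie in levels at least $i$, and two of the three indices of $F'$ lie in levels at most $j$. Some position $a$ therefore has both properties. By \eqref{eq:piece},
\[
\|F'_{[a]}\|\lesssim2^{j/2},\qquad\|F_{[a]}\|_*\lesssim\tr(K^{1/2}P_{\ge i})\le\sum_{b\ge i}2^{-b/2}w_b.
\]
Since $\cM_I$ is a sum of four tensor products of coordinate projections, $|\ip F{\cM_IF'}|\le4\|F_{[a]}\|_*\|F'_{[a]}\|$. This proves \eqref{eq:orth}.

Now choose the offset uniformly at random. A term of \eqref{eq:commutator} vanishes unless $i$ and $j$ lie in different windows, which has probability at most $|i-j|/h$. So the expected absolute value of \eqref{eq:commutator} is at most a constant times
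\[
\frac{\sqrt\ell}h\sum_{j<i\le b}(i-j)2^{(j-b)/2}w_b\lesssim\frac{\sqrt\ell}h\,\nu\le\sqrt\Lambda\,\nu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Since $U=\sum_IU^I$, Lemmas~\ref{lem:light} and~\ref{lem:heavy} give \eqref{eq:goal}. By \eqref{eq:U}, we conclude that $m^2/S^3\lesssim\log m/\log\log m$.
\end{proof}

\section{Concluding remarks}

Together with the results of \cite{Edw} and \cite{CFKS}, our theorems show that, for fixed $2\le r\le k$, the least possible maximum excess of an $r$-cut in an $m$-edge $k$-graph has order
\[
\begin{cases}
m^{1/2}&\text{if }(k,r)\in\{(2,2),(3,2)\},\\[2pt]
m^{2/3}(\log\log m/\log m)^{1/3}&\text{if }(k,r)\in\{(3,3),(4,3)\},\\[2pt]
m^{2/3}&\text{otherwise.}
\end{cases}
\]
We have made no attempt to optimise the constants, and it would be interesting to know how they depend on $k$ and $r$. One could also ask for a structural counterpart of Theorem~\ref{thm:cubic}. Must every $3$-graph whose $3$-cuts all have excess $o(m^{2/3})$ look like a blow-up at many different scales, as those in Section~\ref{sec:upper} do?

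\begin{thebibliography}{9}

\bibitem{BHT} I.~Balla, L.~Hambardzumyan and I.~Tomon, Factorization norms and an inverse theorem for MaxCut, arXiv:2506.23989.

\bibitem{BH} H.~F.~Bohnenblust and E.~Hille, On the absolute convergence of Dirichlet series, \emph{Ann. of Math.} \textbf{32} (1931), 600--622.

\bibitem{CFKS} D.~Conlon, J.~Fox, M.~Kwan and B.~Sudakov, Hypergraph cuts above the average, \emph{Israel J. Math.} \textbf{233} (2019), 67--111.

\bibitem{Edw} C.~S.~Edwards, Some extremal properties of bipartite subgraphs, \emph{Canad. J. Math.} \textbf{25} (1973), 475--485.

\bibitem{EK} P.~Erd\H os and D.~J.~Kleitman, On coloring graphs to maximize the proportion of multicolored $k$-edges, \emph{J. Combin. Theory} \textbf{5} (1968), 164--169.

\bibitem{GW} M.~X.~Goemans and D.~P.~Williamson, Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming, \emph{J. ACM} \textbf{42} (1995), 1115--1145.

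\bibitem{HP} U.~Haagerup and G.~Pisier, Bounded linear operators between $C^*$-algebras, \emph{Duke Math. J.} \textbf{71} (1993), 889--925.

\bibitem{JP} O.~Janzer and J.~Portier, Nearly tight bounds for MaxCut in hypergraphs, arXiv:2511.08501.

\bibitem{RT} E.~R\"aty and I.~Tomon, Large cuts in hypergraphs via energy, arXiv:2410.01682.

\end{thebibliography}

\end{document}
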